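# THE COLLAPSE THRESHOLD FOR LARGE RANDOM HYPERGRAPHS OF GROUP RELATIONS

Claude

*Autonomous unpublished manuscript*

Regard the vertices of a random hypergraph as unknown elements of a group and its hyperedges as equations. We determine when the equations force every unknown to be the identity. In the random triangular group on $N$ generators, each cyclically reduced word of length three is a relator with probability $cN^{-3/2}$. We show that, with high probability, this group is trivial for $c>c^*$ and infinite for $c<c^*$, where $c^*=0.015536\ldots$ is an algebraic number given by the enumeration of planar maps. This proves a conjecture of Antoniuk, Friedgut and Łuczak and identifies the constant. For $0<c<c^*$, the probability that the group is hyperbolic has a limit strictly between 0 and 1. We also show that, in Gromov's model with relators of length $n$, collapse occurs at a distance of exact order $(\log n)/n$ below density one half.

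## 1. Introduction.

1.1. *Motivation.* Darling and Norris [7] study a rule of inference on hypergraphs: a vertex is identified once it lies in a hyperedge whose other vertices have been identified. They compute exactly how far this rule reaches in a Poisson random hypergraph. They offer it as a tractable model for random systems of constraints, where one would really like to know what follows by any valid reasoning. For random Boolean clauses, their motivating example, the threshold has now been shown to exist [6] and has been computed [1]. Here we answer the question when the constraints are equations in a group.

Attach to a hyperedge $\{a,b,x\}$ an equation such as $ab^{-1}x=1$. Identification is then sound, for if two of the unknowns equal 1, so does the third. However, it cannot start without a *patch*, that is, an equation $x=1$. Other inferences need no patch. For example,
$$abx=1,\qquad aby=1,\qquad xy^{-1}z=1$$
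together give $z=1$. Among $N^{3/2}$ random equations in $N$ unknowns, this deduction creates about $N^{1/2}$ patches, and longer deductions create more. Everything which can be deduced is recorded in the group presented by the equations. We ask when that group is trivial.

1.2. *Random triangular groups.* Let $V$ be a set of $N$ generators. Select each cyclically reduced word of length three independently with probability $p=cN^{-3/2}$, where $c>0$ is fixed. The selected words are the relators of a group $\Gamma=\Gamma(N,p)$.

Words which differ by rotation or inversion impose the same relation. We call a class of such words a *triangle*, and picture it with an arrow and a generator on each of its three *sides*. Let $\Lambda$ be the set of triangles containing a selected word. Triangles belong to $\Lambda$ independently, with probability at most $6p$, and with probability asymptotic to $6p$ except for the cubes $a^3$. The natural parameter is
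$$w=6p(2N)^{3/2}=12\sqrt2\,c .$$
*With high probability* means with probability tending to 1.

1.3. *Earlier work.* Gromov [11] discovered that random groups pass from infinite hyperbolic to trivial at density one half; see Ollivier [15]. The triangular model is due to Żuk [18], and there the transition lies at $p=N^{-3/2+o(1)}$. Antoniuk, Łuczak and Świątkowski [3] proved that $\Gamma$ is trivial when $c$ is large. Antoniuk, Friedgut and Łuczak [2] proved that there is a sharp threshold $c(N)N^{-3/2}$, and conjectured that $c(N)$ has a positive limit. Their lower bound has the form $c(N)\ge N^{-o(1)}$. To our knowledge, it has remained open whether $c(N)$ is bounded away from zero.

For random simplicial complexes, Luria and Peled [13] used the enumeration of planar triangulations to bound the threshold for simple connectivity from above, and conjectured that their bound is sharp. The idea that such an enumeration should fix the constant comes from their work.

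1.4. *Surfaces.* By a *surface* we mean a finite set of abstract triangles in which some disjoint pairs of sides are glued, in either direction. We forbid *folds*, that is, gluings of two sides of one triangle which fix their common corner. The result is a compact 2-manifold, possibly disconnected or nonorientable. Unglued sides are *free*.

Let a surface $\Sigma$ have $r$ triangles, $s$ free sides, $k$ components, $v$ interior vertices and $h\le s$ boundary circles. Cap each boundary circle with a disc, and let $g$ be the sum of the Euler genera $2-\chi$ of the resulting closed surfaces. Euler's formula gives
$$2k-g=v+h+(s-r)/2. \tag{1}$$
We call $\Sigma$ *planar* if $g=0$, and define its *complexity* by
$$\kappa(\Sigma)=s+k+g .$$
The *dual graph* has a vertex for each triangle and an edge for each glued pair. It is cellularly embedded in the capped surface. Ungluing a pair of sides never increases $g$.

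1.5. *Purpose of this paper.* A deduction from the relators is a planar diagram. Diagrams which use each relator once can be counted, and this suggests a critical value. The difficulty is to show that diagrams which reuse relators do no better.

Following Ollivier [15] and Babson, Hoffman and Kahle [5], we sort the relators of a diagram by multiplicity. The new step is to assemble the relators above each multiplicity into a surface, and to add the resulting estimates using a slightly concave weight. Concavity produces a gain wherever the diagram branches, and this pays for the complexity of the surfaces with no loss in the constant. We then pass from small diagrams to all diagrams by a form of Gromov's local-to-global principle (compare [17]), which we derive from the planar separator theorem.

1.6. *Critical value.* Let $w^*$ be the least positive root of $432w^4=(1+4w^2)^3$, and put $c^*=w^*/(12\sqrt2)$. Explicitly,
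$$c^*=\frac{\sqrt{3\,(1-2\sin(\pi/18))^2-1}}{24\sqrt2}=0.015536\ldots .$$
This corresponds to about $0.12429\,N^{3/2}$ relators.

## 2. Results.

2.1. *The collapse threshold.*

**Theorem 2.1.** *Let $p=cN^{-3/2}$ and let $N\to\infty$.*

(i) *If $c>c^*$, then $\Gamma(N,p)$ is trivial with high probability.*

(ii) *If $0<c<c^*$, then with high probability $\Gamma(N,p)$ is infinite. Indeed, it has a nonelementary torsion-free hyperbolic quotient.*

2.2. *Hyperbolicity below the threshold.* The usual alternative, hyperbolic or trivial, fails on this scale. Set
$$\mu(c)=\sum_\Sigma \frac{w^{r(\Sigma)}}{|\operatorname{Aut}\Sigma|},$$
where the sum is over isomorphism classes of surfaces homeomorphic to the torus or the Klein bottle. Automorphisms may reverse orientation.

**Theorem 2.2.** *If $0<c<c^*$, then $0<\mu(c)<\infty$ and*
$$\mathbb P\big(\Gamma(N,cN^{-3/2})\text{ is hyperbolic}\big)\to e^{-\mu(c)} .$$

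**Example 2.1.** The relators $abx$ and $axb$ form a torus, and force $b$ and $x$ to commute. The expected number of such pairs has order $N^3p^2=c^2$. We shall see that $b$ and $x$ then generate a copy of $\mathbb Z^2$.

2.3. *Long relators.* A simpler form of the method applies to Gromov's original model. Fix $d\ge2$ generators and put $\theta=2d-1$. Take $M$ independent relators, uniform among the reduced words of length $n$, or else uniform among the cyclically reduced ones.

**Theorem 2.3.** *If $d<M\le n^{-333}\theta^{n/2}$, then the group is infinite, torsion-free and hyperbolic with high probability as $n\to\infty$.*

Write $M=\theta^{(1/2-f)n}$. Duchin et al. [8] proved that the group has order at most two when $f\le(\frac14-o(1))(\log_\theta n)/n$. They proved hyperbolicity when $f$ exceeds a constant times $((\log n)/n)^{1/3}$. Theorem 2.3 shows that $(\log n)/n$ is the correct order.

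The exponent 333 is not optimized, and we do not find the sharp threshold in this model. Nor do we treat the case $c=c^*$, or the simplicial conjecture of [13].

## 3. Counting surfaces.

3.1. *Planar maps.* A *planted map* is a connected planar map with one vertex of degree 1, the root, and all other vertices of degree 3. Let $b_r$ be the number of loopless planted maps with $r$ vertices of degree 3. Up to orientation, these are the duals of the connected planar surfaces with one free side. A loop would correspond to a fold.

**Lemma 3.1.** *The series $\sum_r b_rw^r$ has radius of convergence $w^*$.*

*Proof.* First allow loops. Deleting the root and smoothing its neighbor gives, for $r\ge3$, a bijection with rooted cubic planar maps. By the enumeration of these [14], the generating function is
$$F(x)=\sum_{j\ge0}\frac{2^{2j+1}(3j)!!}{(j+2)!\,j!!}\,x^{2j+1},$$
with radius of convergence $432^{-1/4}$.

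Now allow further leaves, each of weight $y$, and give weight $w$ to vertices of degree 3. Let $A(w,y)$ count all such maps and let $B(w,y)$ count the loopless ones. Replacing each vertex bearing a loop by a leaf shows that $A(w,y)=B(w,y+w)$.

The trees are counted by $T=y+wT^2$. Any other map arises uniquely from a planted map, with $r$ cubic vertices and $(3r+1)/2$ edges, by attaching trees along both sides of its edges. Each edge contributes a factor $P=(1-2wT)^{-1}=(1-4wy)^{-1/2}$. Hence $A=T+P^{1/2}F(wP^{3/2})$. Putting $y=-w$, we obtain the identity of power series
$$\sum_r b_rw^r=\frac{1-\sqrt{1+4w^2}}{2w}+(1+4w^2)^{-1/4}F\big(w(1+4w^2)^{-3/4}\big).$$
The argument of $F$ has positive derivative on $[0,1/\sqrt2)$, and reaches $432^{-1/4}$ at $w^*<1/\sqrt2$. By Pringsheim's theorem for $F$, the right side is analytic along $[0,w^*)$ and singular at $w^*$. Pringsheim's theorem for the left side finishes the proof. □

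3.2. *Surfaces of given complexity.*

**Lemma 3.2.** *For each $u\in(0,w^*)$ there is a constant $C$ such that the number of isomorphism classes of surfaces with $r$ triangles and complexity $\kappa$ is at most*
$$u^{-r}\exp\{C\kappa\log^3(r+2)\}.$$

*Proof.* Fix $u_1\in(u,w^*)$, so that $b_j\le C_0u_1^{-j}$ for all $j$.

Consider first planar surfaces with $s$ free sides, in which each of the $k$ components has a free side. Orient each component and take one of its free sides as root. To every other free side attach a fixed loopless planted map with three cubic vertices, and mark the edge of attachment. This encodes the surface by $k\le s$ loopless planted maps, of total size $r+3(s-k)\le10r$, with $s-k$ marked edges. So there are at most $u_1^{-r}(C_1r)^{s}$ such surfaces.

We reduce a general surface to this case by ungluing a few pairs. Let $\delta\in(0,1]$. As in [4], grow a ball $B_j$ in the dual graph until $|B_{j+1}|\le(1+\delta)|B_j|$. Cut $B_j$ off, and repeat in the remaining graph. Since degrees are at most 3, this cuts at most $3\delta r$ edges in all. Each piece has radius at most $\rho=2\delta^{-1}\log r$, and the Euler genera $g_i$ of the pieces sum to at most $g$.

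In a piece with $g_i>0$, take a breadth-first spanning tree from the center. There are $g_i$ further edges which, together with the tree, cut the capped surface into a disc; this is the tree–cotree decomposition [9]. Retain only these edges and the tree paths joining their ends to the center. The complement is still a disc, and the retained graph has at most $2g_i(\rho+1)$ vertices. Unglue all sides of the corresponding triangles. The piece is now planar. Finally, unglue one pair in each remaining closed component.

The number of pairs unglued is at most
$$m=3\delta r+6\kappa(\rho+1)+\kappa .$$
Each can be restored in at most $18r^2$ ways. So the number of surfaces is at most $u_1^{-r}(r+2)^{C_2(\kappa+m)}$, with $C_2$ independent of $\delta$. Take $\delta=\delta_0/\log(r+2)$, where $\delta_0\le 1$ satisfies $e^{3C_2\delta_0}\le u_1/u$. □

## 4. Collapse above the critical value.

4.1. *Excess.* For a set $W$ of triangles, let $V(W)$ be the set of generators which occur in $W$, and let $\deg_W(a)$ be the number of sides labeled $a$. Define
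$$L(W)=2|V(W)|-3|W|=\sum_{a\in V(W)}(2-\deg_W(a)).$$
Since $N^{|V(W)|}p^{|W|}=c^{|W|}N^{L(W)/2}$, we have, for fixed $r$ and $j$,
$$\mathbb E\,\#\{W\subseteq\Lambda:|W|\le r,\ L(W)\le j\}=O(N^{j/2}). \tag{2}$$

4.2. *Creation of patches.*

**Lemma 4.1.** *If $c>c^*$, then for every fixed $J$, with high probability at least $J\sqrt N$ generators equal 1 in $\Gamma$.*

*Proof.* By Lemma 3.1 we can fix $r$ with $b_rw^r>2J$. Take a loopless planted map with $r$ cubic vertices, and label its $(3r+1)/2$ edges by distinct generators, with arrows. Dually, we obtain a set $W$ of $r$ distinct triangles forming a disc, whose boundary is a single generator. Call $W$ a *certificate* for that generator. If $W\subseteq\Lambda$, the generator equals 1 in $\Gamma$.

Each certificate arises from at most two labeled maps, one for each orientation. So the number $X$ of certificates in $\Lambda$ satisfies
$$\mathbb EX\ge(\tfrac12-o(1))\,b_r(2N)^{(3r+1)/2}(6p)^r=(\tfrac12-o(1))\,b_rw^r\sqrt{2N}.$$

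Let $W,W'$ be certificates and put $H=W\cap W'$. Since $L(W)=L(W')=1$, we have $L(W\cup W')\le2-L(H)$. Also, $L(H)$ is the number of generators occurring exactly once in $H$. By connectedness, this is at least 1 if $H\ne\varnothing$. Thus (2) gives $\operatorname{Var}X=O(\sqrt N)$.

Suppose now that $W\ne W'$ certify the same generator $z$. If $z\in V(H)$, then $L(H)\ge2$, because $H$ is a proper subset of $W$. If $z\notin V(H)$, the additional shared generator gives $L(W\cup W')\le-L(H)$. In both cases $L(W\cup W')\le0$, so the expected number of such pairs is $O(1)$. Hence the number of certified generators is at least $X-o(\sqrt N)$ with high probability, and Chebyshev's inequality completes the proof. □

4.3. *Proof of Theorem 2.1*(i). Write $c=c_1+2\delta$, with $c_1>c^*$ and $\delta>0$. We may suppose that the relators contain three independent samples, with parameters $c_1$, $\delta$ and $\delta$. By Lemma 4.1, the first sample gives a set $S$ of $\lceil2\sqrt N/\delta\rceil$ trivial generators.

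Order $V$, and join $x<y$ in $V\setminus S$ if the second sample contains a word $xy^{-1}z$ with $z\in S$. This is an Erdős–Rényi graph with edge probability $(2+o(1))/N$. With high probability it has a component $U$ of size at least $N/2$. All generators in $U$ are equal in $\Gamma$.

A generator $x$ is therefore trivial if the third sample contains a word $xyz^{-1}$, with distinct $y,z\in U\setminus\{x\}$. The probability that this fails for some $x$ is at most $N\exp(-\delta\sqrt N/5)$, for large $N$. □

## 5. Small sets of relators.

In Sections 5 and 6 we fix $0<c<c^*$ and $u\in(w,w^*)$, take $N$ large, and set
$$\varepsilon=\log(u/w),\qquad R=\lceil\log^3N\rceil,\qquad \omega=\log\log N .$$
Constants may depend on $c$ and $u$.

5.1. *Sparsity.* A *surface on* a set $W$ of triangles is obtained by gluing, for each generator, at most one pair of sides with that label, so that the arrows agree. There are no folds, because the words are cyclically reduced.

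**Lemma 5.1.** *There is a constant $C$ such that, with high probability, every nonempty $W\subseteq\Lambda$ with $|W|\le2R$ and every surface $\Sigma$ on $W$ satisfy*
$$\varepsilon|W|\le\tfrac12L(W)\log(2N)+C\omega^3\kappa(\Sigma). \tag{3}$$

*Proof.* Fix $r=|W|$, $L=L(W)$ and $\kappa=\kappa(\Sigma)$, and choose an unlabeled surface. Its glued pairs receive distinct generators. Each free side receives a new generator, or repeats an earlier one in one of two directions. So there are at most $(1+6r)^\kappa(2N)^{(L+3r)/2}$ labelings. For each, the probability that $W\subseteq\Lambda$ is at most $(6p)^r$. By Lemma 3.2, the expected number of pairs $(W,\Sigma)$ with these parameters is at most
$$e^{-\varepsilon r}(2N)^{L/2}\exp\{C'\kappa\log^3(r+2)\}. \tag{4}$$
Now $\log(r+2)\le4\omega$ and $\kappa\ge1$. So, for $C$ large, (4) is at most $e^{-\omega^3}$ whenever (3) fails. There are $O(R^3)=e^{O(\omega)}$ triples $(r,L,\kappa)$. □

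5.2. *Exceptional sets.* Call $W\subseteq\Lambda$ *exceptional* if $|W|\le R$ and some surface on $W$ is a sphere, a projective plane, a torus or a Klein bottle. Every generator of such a set occurs exactly twice in it, so $L(W)=0$ and the surface is unique. Let $\Lambda_0$ be the union of the exceptional sets, and put $V_0=V(\Lambda_0)$ and $\Lambda_1=\Lambda\setminus\Lambda_0$.

**Lemma 5.2.** *With high probability, $|\Lambda_0|\le\omega$ and no two exceptional sets share a generator. The number of exceptional tori and Klein bottles converges in distribution to a Poisson variable of mean $\mu(c)\in(0,\infty)$.*

*Proof.* Apply (4) with $L=0$ and $\kappa\le3$. The expected number of exceptional sets of size $r$ is at most $3\exp\{-\varepsilon r+3C'\log^3(r+2)\}$, uniformly in $N$. Hence $\mathbb E|\Lambda_0|=O(1)$, which gives the first claim.

Let $U$ be a union of distinct exceptional sets. Every generator of $U$ has degree at least 2. If all have degree 2, then the sets are the components of a closed surface on $U$, and so share no generator. Thus any sharing forces $L(U)\le-1$. For $U\subseteq\Lambda_0$ this contradicts (3), applied to the surface with no gluings, which has complexity $4|U|\le4\omega$.

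Now fix a torus or Klein bottle $\Sigma$ with $r$ triangles. It has $(1+o(1))(2N)^{3r/2}$ labelings by distinct generators with arrows. The resulting triangles are distinct, since two equal ones would form a sphere, and none is a cube. So $\operatorname{Aut}\Sigma$ acts freely on the labelings, and the expected number of copies of $\Sigma$ in $\Lambda$ tends to $w^r/|\operatorname{Aut}\Sigma|$.

Consider the factorial moments of the number of copies of bounded size. Tuples which share a generator contribute $O(N^{-1/2})$, by (2) and the bound $L(U)\le-1$. So these moments converge to those of a Poisson variable. The uniform bound above removes the restriction on size and shows that $\mu(c)<\infty$. Example 2.1 shows that $\mu(c)>0$. □

## 6. The isoperimetric inequality.

Throughout this section we assume (3)and the first two conclusions of Lemma 5.2. The arguments are then deterministic.

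6.1. *Diagrams.* A *diagram* over $\Lambda_1$ is a surface $D$ in which each triangle is identified with a member of $\Lambda_1$, so that glued sides have the same label and arrow. A member may be used many times. The diagram is *reduced* if no glued pair consists of two copies of the same side of the same member. Write $|D|$ for the number of triangles, and $\ell(D)$ for the number of free sides whose labels lie *outside* $V_0$.

**Proposition 6.1.** *Every reduced planar diagram $D$ over $\Lambda_1$ with $|D|\le R$ satisfies*
$$|D|\le K\ell(D),\qquad K=e\,\varepsilon^{-1}\log N .$$

*Proof.* Unglue all sides labeled in $V_0$. The diagram remains reduced and planar, and $\ell=\ell(D)$ is unchanged.

*Step 1: Level surfaces.* Let $m(\tau)$ be the number of copies of $\tau\in\Lambda_1$ in $D$, and give each side of $\tau$ this multiplicity. For each generator $a$, list the sides labeled $a$ in order of multiplicity, $m_1(a)\ge m_2(a)\ge\cdots$, padding with zeros. Put
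$$q_a=\sum_{i\ge3}m_i(a)\quad(a\notin V_0),\qquad q_a=\sum_{i\ge1}m_i(a)\quad(a\in V_0),\qquad Q=\sum_aq_a .$$
For $a\notin V_0$, let $\ell_a$ count the free sides of $D$ labeled $a$. Each copy of the first side is free or is glued to a copy of a different side. Hence
$$m_1(a)-m_2(a)\le q_a+\ell_a . \tag{5}$$

For $1\le t\le\max_\tau m(\tau)$, let $W_t=\{\tau:m(\tau)\ge t\}$. Form a surface $\Sigma_t$ on $W_t$ by gluing the first two sides of each $a\notin V_0$ with $m_2(a)\ge t$. Denote its parameters by $s_t,k_t,g_t,v_t,\kappa_t$. Then $\sum_t|W_t|=|D|$ and, by (5),
$$\sum_ts_t=\sum_{a\notin V_0}(m_1(a)-m_2(a))+Q\le\ell+2Q. \tag{6}$$

*Step 2: Total complexity.* Call a glued pair in $D$ *ordinary* if it joins copies of a first side and a second side. As $D$ is reduced, any other glued pair contains a side of rank at least 3. There are at most $Q$ such pairs, and they meet at most $2Q$ vertices.

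Consider an interior vertex of $D$ surrounded by ordinary pairs. Its corners run one or more times around an interior vertex $x$ of $\Sigma_1$. The number of vertices of $D$ lying over $x$ in this way is at most the least multiplicity $m(x)$ of a triangle at $x$. On the other hand, $x$ is an interior vertex of $\Sigma_t$ for every $t\le m(x)$. Therefore
$$v(D)\le\sum_tv_t+2Q .$$
Since $D$ is planar and has at most $\ell+Q$ free sides, (1) gives $v(D)\ge|D|/2-\frac32(\ell+Q)$. Also by (1), $g_t-2k_t\le|W_t|/2-v_t$. Combining these,
$$\sum_t(g_t-2k_t)\le\tfrac32\ell+\tfrac72Q. \tag{7}$$

A closed component of $\Sigma_t$ has Euler genus $\gamma\ge3$, because $\Lambda_1$ contains no exceptional set. So it satisfies $1+\gamma\le4(\gamma-2)$. Every other component has a free side, and satisfies $1+\gamma\le4(\gamma-2)+9$. Hence $k_t+g_t\le4(g_t-2k_t)+9s_t$. With (6) and (7), this gives
$$\sum_t\kappa_t\le16\ell+34Q. \tag{8}$$

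*Step 3: The inequality at each level.* The disjoint union of $\Sigma_t$ and the exceptional surfaces is a surface on $W_t\cup\Lambda_0$. Its complexity is at most $\kappa_t+3\omega\le4\omega\kappa_t$. So (3) yields
$$\varepsilon|W_t|\le\tfrac12L_t\log(2N)+4C\omega^4\kappa_t , \tag{9}$$
where $L_t=L(W_t\cup\Lambda_0)$. Each generator in $V_0$ has degree 2 in $\Lambda_0$, so
$$L_t=\sum_{a\notin V_0}\Big(1_{m_1(a)\ge t}-\sum_{i\ge2}1_{m_i(a)\ge t}\Big)-\sum_{a\in V_0}\sum_{i\ge1}1_{m_i(a)\ge t}.$$

*Step 4: Concave weights.* Put $\alpha=1-1/\log R$ and $\phi_t=t^\alpha-(t-1)^\alpha\in(0,1]$. For $1\le m\le R$ we have $e^{-1}\le m^{\alpha-1}\le1$. In particular,
$$\sum_t\phi_t|W_t|=\sum_\tau m(\tau)^\alpha\ge|D|/e .$$

We bound the contribution of each generator $a$ to $\sum_t\phi_tL_t$. If $a\notin V_0$ and $m_2\ge1$, then by concavity and (5) it is
$$m_1^\alpha-m_2^\alpha-\sum_{i\ge3}m_i^\alpha\ \le\ m_2^{\alpha-1}\big(\alpha(m_1-m_2)-q_a\big)\ \le\ \ell_a-\frac{q_a}{e\log R}.$$
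If $a\notin V_0$ and $m_2=0$, the last bound still holds, since $q_a=0$ and $m_1^\alpha\le\ell_a$. If $a\in V_0$, the contribution is at most $-q_a/e$. Hence
$$\sum_t\phi_tL_t\le\ell-\frac{Q}{e\log R}.$$

Multiply (9) by $\phi_t$, sum over $t$, and use (8):
$$\frac{\varepsilon|D|}{e}\le\frac{\log(2N)}2\Big(\ell-\frac Q{e\log R}\Big)+4C\omega^4(16\ell+34Q).$$
Since $\omega^4\log R=o(\log N)$, for large $N$ the coefficient of $Q$ is negative and that of $\ell$ is at most $\log N$. □

6.2. *Diagrams of any size.* We use the following theorem of Lipton and Tarjan [12]. There is an absolute constant $C_*$ such that, from any planar graph with $A$ vertices, one can remove at most $C_*A/\sqrt R$ vertices so that every remaining component has at most $R$ vertices.

**Proposition 6.2.** *Every reduced planar diagram $D$ over $\Lambda_1$ satisfies $|D|\le2K\ell(D)$.*

*Proof.* Apply the theorem to the dual graph, and unglue all sides of the selected triangles. This creates at most $6C_*|D|/\sqrt R$ free sides. Applying Proposition 6.1 to each component gives
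$$|D|\le K\big(\ell(D)+6C_*|D|/\sqrt R\big).$$
The result follows because $K/\sqrt R\to0$. □

6.3. *Facts from group theory.* We need the following standard results.

(a) A word $x$ which is trivial in a presented group bounds a van Kampen diagram, and a diagram of least area is reduced. A finitely presented group is hyperbolic if and only if this least area is $O(|x|)$. A hyperbolic group contains no $\mathbb Z^2$.

(b) If a presentation has no reduced spherical diagram, then its presentation complex is aspherical [10]. The fundamental group of a finite aspherical complex is torsion-free.

(c) Let a finitely generated group have a finite presentation relative to a hyperbolic subgroup, with linear relative Dehn function. Then the group is hyperbolic [16].

Any family of triangles in a reduced van Kampen or spherical diagram, glued along their common edges, forms a reduced planar diagram in our sense.

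6.4. *Proof of Theorem 2.1*(ii). Let $\Gamma'$ be the quotient of $\Gamma$ obtained by killing $V_0$. Its presentation complex $X$ has an edge for each element of $V$, a triangle for each element of $\Lambda_1$, and a monogon for each element of $V_0$.

In a reduced spherical diagram over $X$, the triangles form a diagram with $\ell=0$. By Proposition 6.2, there are no triangles. A sphere made of two monogons is not reduced. So $X$ is aspherical and $\Gamma'$ is torsion-free. With high probability,
$$\chi(X)=1-N+|\Lambda_1|+|V_0|>1,$$
so $\Gamma'$ is neither trivial nor infinite cyclic.

By Proposition 6.2 again, a least-area diagram for a trivial word $x$ has at most $2K|x|$ triangles. Each monogon borders a triangle or the boundary, so there are at most $(6K+1)|x|$ monogons. Thus $\Gamma'$ is hyperbolic. Being torsion-free and not cyclic, it is nonelementary. □

6.5. *Proof of Theorem 2.2.* Put $\Gamma_0=\langle V_0\mid\Lambda_0\rangle$. Its presentation complex is the disjoint union of the exceptional surfaces, with all vertices identified. So $\Gamma_0$ is the free product of their fundamental groups and a free group.

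Let $x$ be a word which is trivial in $\Gamma$ and has $j$ letters outside $V_0^{\pm1}$. In a least-area diagram for $x$, the triangles from $\Lambda_1$ form a diagram $D$. Each free side of $D$ lies on the boundary or borders a triangle from $\Lambda_0$. Hence $\ell(D)\le j$, and so $|D|\le2Kj$.

Taking $j=0$ shows that $\Gamma_0$ embeds in $\Gamma$. The general case shows that the Dehn function of $\Gamma$ relative to $\Gamma_0$ is linear.

If there is an exceptional torus or Klein bottle, then $\Gamma$ contains $\mathbb Z^2$ and is not hyperbolic. Otherwise $\Gamma_0$ is a free product of finitely many copies of $\mathbb Z$ and $\mathbb Z/2$, and $\Gamma$ is hyperbolic by (c). By Lemma 5.2, the probability of the second case tends to $e^{-\mu(c)}$. □

## 7. Long relators.

We prove Theorem 2.3, now taking $R=n^3$. Diagrams are made of $n$-gons, each identified with one of the $M$ relators. A *position* is a relator together with one of its $n$ places. A diagram is reduced if glued sides always have different positions. If a relator is not cyclically reduced, we allow a fold at the junction of its two ends.

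7.1. *Schemes.* Take an ordered list of $r\le R$ relators with distinct indices, and order their positions lexicographically. A *run* requires an interval of positions in one relator to repeat another interval, or its inverse, with each position copying an earlier position. A *scheme* consists of $z$ runs on disjoint intervals. Let $y$ be their total length.

For given $r$ and $z$ there are at most $M^r$ lists, and at most $(2r^2n^3)^z\le n^{10z}$ schemes on each. Choosing letters in order, we see that at most $2^r\theta^{rn-y}$ lists of reduced words satisfy a scheme. There are at least $\theta^n$ cyclically reduced words of length $n$. So, in either model, a scheme holds with probability at most $2^r\theta^{-y}$. It follows that every scheme which holds satisfies
$$y\log\theta\le r\log(2Mn)+11z\log n, \tag{10}$$
except on an event of probability at most $\sum_{r\ge1,\,z\ge0}n^{-r-z}=o(1)$. We assume (10) from now on.

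7.2. *Small diagrams.* Let $D$ be a connected reduced planar diagram with $A\le R$ faces and $\ell$ free sides. Join its glued edges into maximal *arcs*, by suppressing interior vertices of degree 2. If an arc closes up with no vertex on it, then $D$ consists of two faces and that one arc. Otherwise, let there be $a$ arcs and $v$ remaining interior vertices. At most $A$ of these have degree 1, so $3v\le2a+2A$. Euler's formula gives $a\le v+A+\ell$. In either case there are at most $5(A+\ell)$ arcs.

List the relators of $D$ in decreasing order of multiplicity. Assign each glued edge to the side with the later position. Cut an arc where it passes the end of either relator, and where the order of its two positions changes. This divides it into at most six runs. In all, we get at most $30(A+\ell)$ runs, of total length $(nA-\ell)/2$, each assigned to a face.

For each relator, choose one of its copies uniformly at random. For each $t$, the runs assigned to the chosen copies of relators of multiplicity at least $t$ form a scheme on those relators, and this scheme holds. Sum (10) over $t$ and average over the choices. A run on a relator of multiplicity $m$ is chosen with probability $1/m$, and is then counted $m$ times. Therefore
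$$\tfrac12(nA-\ell)\log\theta\le A\log(2Mn)+330(A+\ell)\log n .$$
Our assumption on $M$ gives $\log(2Mn)\le\frac12n\log\theta-331\log n$. Hence $A\le331\ell$ for large $n$.

7.3. *Proof of Theorem 2.3.* For a reduced planar diagram of any size, the argument of Proposition 6.2 gives
$$A\le331\big(\ell+2nC_*A/\sqrt R\big).$$
Since $n/\sqrt R\to0$, we have $A\le662\ell$ for large $n$. By (a) and (b) of Section 6.3, the group is hyperbolic and torsion-free, and its presentation complex is aspherical. This complex has Euler characteristic $1-d+M>1$. So the group is nontrivial, and hence infinite. □
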